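\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{note}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\oD}{\overline{\mathbb D}}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathfrak e}
\newcommand{\hg}{\widehat\gamma}
\renewcommand{\Re}{\operatorname{Re}}
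\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\InjRad}{InjRad}

\begin{document}
\title[Ergodicity on large perturbed surfaces]{Quantum ergodicity on large surfaces with variable curvature and potentials of fixed strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum ergodicity and quantum mixing, on fixed spectral windows, for Schr\"odinger operators on large surfaces of variable curvature. The surfaces are conformal deformations of hyperbolic surfaces which converge to the disc in the Benjamini--Schramm sense, with injectivity radius and spectral gap bounded below. The potential and the deformation are arbitrary bounded functions whose size is below a threshold independent of the surface. They need not be random, periodic or smooth, and they need not vanish in the limit. The eigenfunctions equidistribute according to the Green function of the universal cover.
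\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed hyperbolic surface with area element $dx$, and let $V$ and $m>0$ be bounded real functions on $X$. We study the eigenequation
\[
(-\Delta+V)\psi=\nu\, m\,\psi .
\]
For $m=1$ this is the Schr\"odinger equation with potential $V$. For $V=0$ it is the Laplace eigenequation of the hyperbolic metric multiplied by $m$, and every metric on a closed orientable surface of genus at least two has this form. We ask whether the eigenfunctions with $\nu$ in a fixed interval equidistribute as $X$ grows.

A toy case shows the difficulty. On a long interval, the eigenfunctions of $-d^2/dx^2$ are sines, and they equidistribute. A random potential of any fixed strength, however weak, localises them \cite{GMP}. A perturbation of size $\eps$ is negligible for times much shorter than $1/\eps$, whereas equidistribution depends on arbitrarily long times. Negative curvature does not by itself remove the problem. On the hyperbolic disc, radial potentials lead back to one dimension, and an arbitrarily weak one can create an eigenvalue anywhere in $(1/4,\infty)$. We show that large expanding surfaces are nevertheless stable under \emph{every} small perturbation.

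\subsection{Quantum ergodicity in the large-scale limit}
The classical theorem of \v{S}nirel'man, Zelditch and Colin de Verdi\`ere \cite{Sn,Ze87,CdV} concerns high frequencies on a fixed manifold and requires no symmetry. Its large-scale counterpart was proved for regular graphs by Anantharaman and Le Masson \cite{ALM}, and for hyperbolic surfaces by Le Masson and Sahlsten \cite{LMS}. Anantharaman and Saha \cite{AnSaha} extended the latter to differential and finite-propagation observables. Hippi \cite{Hi} proved the off-diagonal decay called quantum mixing \cite{Ze96}. Other locally symmetric spaces are treated in \cite{ABLM,BMMP}. These works rely on the homogeneity of the limit space.

On graphs, homogeneity was removed by Anantharaman and Sabri \cite{AnSabri}. They deduce quantum ergodicity from bounds on the Green function of a limiting tree. For weak random potentials, such bounds come from the recursive structure of the tree \cite{Kl,ASW,FHS}. Bordenave, Letrouit and Sabri \cite{BLS} treat Schreier graphs under resolvent assumptions on the limiting Cayley graph. For independent weak disorder, absolutely continuous spectrum has recently been obtained on some infinite graphs with cycles \cite{BO,OAI}.

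On surfaces, the closest result is that of Hippi, Lequen, Mikkelsen, Sahlsten and Uebersch\"ar \cite{HLMSU}. They prove quantum ergodicity and mixing for bounded potentials with $\|V\|_{L^2(X)}^2=o(\Vol(X))$, so that the limiting operator is still the free Laplacian. They ask how far this condition can be relaxed. We treat perturbations which are present on the whole surface and survive in the limit, with no spectral assumption on the limiting operator.

\subsection{Main result}

\subsubsection*{Framework}
Let $X_p=\Gamma_p\backslash\DD$, $p\in\mathbb N$, be closed connected oriented hyperbolic surfaces satisfying the assumptions of \cite{LMS,AnSaha}:
\begin{enumerate}
\item for every $r>0$, $\Vol\{x:\InjRad_{X_p}(x)<r\}=o(\Vol(X_p))$;
\item $\InjRad(X_p)\geq l_{\min}>0$;
\item the first non-zero eigenvalue of $-\Delta_{X_p}$ is at least $\nu_*>0$.
\end{enumerate}
Let $V_p,m_p$ be bounded measurable real functions on $X_p$, with $m_p\geq1/2$. The operator
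\[
H_p=m_p^{-1}(-\Delta+V_p)
\]
is self-adjoint on $L^2(X_p,m_p\,dx)$. Let $(\nu_{j,p},\psi_{j,p})$ be any orthonormal eigendata, and let $N(X_p,J)$ count the eigenvalues in $J$. Denote by $R_z$ the resolvent of the lift of $H_p$ to $\DD$, and by $G_p(x,y;z)$ its kernel with respect to $m_p(y)\,dy$.

An \emph{observable of range $S$} is an operator $A_p$ of norm at most one on $L^2(\DD)$ which commutes with $\Gamma_p$ and enlarges supports by at most $S$. It acts on periodic functions, hence on $L^2(X_p)$, with norm $O_S(1)$. With $\mathcal D_p$ a bounded fundamental domain, put
\[
\tau_p(T)=\frac{\Tr(\one_{\mathcal D_p}T\one_{\mathcal D_p})}{\Vol(X_p)},
\qquad
\langle A_p\rangle_z=\frac{\tau_p(A_p\Im R_z)}{\tau_p(\Im R_z)} .
\]
For multiplication by a function $a$, this reads
\[
\langle a\rangle_z=\frac1{\Vol(X_p)}\int_{X_p}a\,\rho_{p,z}\,m_p\,dx,
\qquad \rho_{p,z}(x)=\frac{\Im G_p(x,x;z)}{\tau_p(\Im R_z)} .
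\]
This average, and the order of the limits below, are the analogues of those in \cite{AnSabri}.

\begin{theorem}\label{thm:main}
Let $J\subset(1/4,\infty)$ be a compact interval with non-empty interior. There exist $\eps_0,\eta_0,C>0$, depending only on $J$ and $\nu_*$, with the following property. Assume that
\[
\|V_p\|_\infty+\|m_p-1\|_\infty\leq\eps_0\qquad\text{for all }p,
\]
and let $(A_p)$ be any sequence of observables of fixed range.
\begin{enumerate}
\item[(a)] \emph{(Quantum ergodicity)}
\[
\lim_{\eta\downarrow0}\limsup_{p\to\infty}\frac1{N(X_p,J)}\sum_{\nu_{j,p}\in J}
\big|\langle A_p\psi_{j,p},\psi_{j,p}\rangle-\langle A_p\rangle_{\nu_{j,p}+i\eta}\big|^2=0 .
\]
\item[(b)] \emph{(Quantum mixing)} For every $\omega\in\RR$,
\[
\lim_{\eta\downarrow0}\limsup_{p\to\infty}\frac1{N(X_p,J)}
\sum_{\substack{j\neq k,\ \nu_{j,p},\nu_{k,p}\in J\\|\nu_{j,p}-\nu_{k,p}-\omega|\leq\eta}}
|\langle A_p\psi_{k,p},\psi_{j,p}\rangle|^2=0 .
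\]
\item[(c)] \emph{(The limiting density is spread out)} For $\Re z\in J$ and $0<\Im z\leq\eta_0$, the mean of $\rho_{p,z}^2$ over $X_p$ is at most $C$. The mean of $|\rho_{p,z}-1|$ tends to zero with $\|V_p\|_\infty+\|m_p-1\|_\infty+\Im z$, uniformly in $p$ and $\Re z$.
\end{enumerate}
\end{theorem}

\begin{remark}
If a metric has curvature in $[-1-\eps,-1+\eps]$, the maximum principle gives $(1+\eps)^{-1}\leq m\leq(1-\eps)^{-1}$. In negative curvature, assumptions (1)--(3) are preserved, up to constants, by uniformly bi-Lipschitz changes of metric. The theorem therefore applies to the Laplacian of every sequence of surfaces with sufficiently pinched negative curvature which satisfies (1)--(3).
\end{remark}

\begin{remark}
The observables of \cite{AnSaha} satisfy $|Au(x)|\leq C\|u\|_{C^k(\BB(x,S))}$. They are covered when the derivatives of $V_p$ and $m_p$ are uniformly bounded. Choose $F(\nu)=F_0(\sqrt{\nu+1})$ without zeros on $J$, with $F_0$ even and $\widehat{F_0}\in C_c^\infty$. By finite speed of propagation and elliptic regularity, $AF(H_p)$ is a bounded multiple of an observable of fixed range. Its matrix elements are those of $A$ multiplied by $F(\nu_{k,p})$. For $V_p=0$ and $m_p=1$, the kernel $\Im G_p$ tends to a multiple of the spherical function as $\eta\to0$, which gives the average found in \cite{AnSaha}.
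\end{remark}

The proof uses compactness, so it gives neither a value of $\eps_0$ nor a rate of convergence. Section~\ref{sec:green} bounds the Green function up to the real axis. Section~\ref{sec:schur} proves a Schur lemma for waves at infinity, which takes the place of Nevo's ergodic theorem in \cite{LMS,AnSaha}. Section~\ref{sec:proof} returns to the surfaces.

\section{Definitions and preliminary results}

\begin{note}
Fix a compact interval $I\subset(1/4,\infty)$ containing $J$ in its interior. For $E\in I$, write $E=\frac14+\lambda^2$ with $\lambda>0$, and $s=\frac12-i\lambda$. The origin of the unit disc $\DD$ is $o$, and $P(x,\xi)=(1-|x|^2)/|\xi-x|^2$ is the Poisson kernel. Gradients and integrals on $\DD$ are hyperbolic. We write $\BB(x,r)$ for balls and $\Omega_r(x)=\BB(x,r+1)\setminus\BB(x,r)$. We put $\theta_r=\theta(d(o,\cdot)-r)$, where $\theta$ is smooth and non-increasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Implicit constants may depend on $I$ and on the number $\beta$ in \eqref{eq:gap}.
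\end{note}

\subsection{Weights on the disc}
Set
\[
\Lambda(x,y)=\cosh^2\frac{d(x,y)}2=\frac{|1-\bar xy|^2}{(1-|x|^2)(1-|y|^2)}\asymp e^{d(x,y)},
\qquad
\|F\|_{x,a}^2=\int_\DD\Lambda(x,\cdot)^a|F|^2 .
\]
Let $\cH$ and $\cH'$ be the mutually dual spaces with norms $\|\cdot\|_{o,1}$ and $\|\cdot\|_{o,-1}$. For $x,b\in\DD$, define
\[
\chi_{x,b}(w)=\frac{\Lambda(b,w)}{\Lambda(x,b)\Lambda(x,w)},\qquad\text{so that}\qquad \chi_{o,b}(w)=|1-\bar bw|^2 .
\]
This function extends smoothly to $\oD$. Seen from $x$, it is small only in the direction of $b$. With $\chi=\chi_{x,b}$ and $\Lambda=\Lambda(x,\cdot)$, a computation at $x=o$ gives, uniformly in $x$ and $b$,
\begin{equation}\label{eq:chi}
\Lambda^{-1}\leq2\chi^{1/2}\leq4,\qquad
|\nabla\chi|+|\Delta\chi|\lesssim\Lambda^{-1}\chi^{1/2}\lesssim\chi,\qquad
\chi\Lambda\leq\Lambda(b,\cdot).
\end{equation}

\begin{lemma}\label{lem:Phi}
Let $\varpi$ be a finite positive measure on $\oD$, let $b\in\DD$, and put $\Phi(x)=\varpi(\chi_{x,b})$. For all $x\in\DD$ and $r>0$,
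\[
\chi_{x,b}\Phi\leq4\Phi(x),\qquad \int_{\partial\BB(x,r)}\chi_{x,b}\Phi\leq4\pi\Phi(x).
\]
\end{lemma}

\begin{proof}
Take $x=o$. We have
\[
\chi_{o,b}(y)\chi_{y,b}(w)=\chi_{o,b}(w)\chi_{y,o}(w),\qquad \chi_{y,o}(w)=\frac{(1-|y|^2)^2}{|1-\bar yw|^2}\leq4 .
\]
The integral of $\chi_{y,o}(w)$ over $|y|=t$, for hyperbolic length, is $4\pi t(1-t^2)/(1-t^2|w|^2)\leq4\pi$. Integrate in $w$.
\end{proof}

\subsection{A directional fundamental solution}
The kernel of $(-\Delta-E-i0)^{-1}$ is $g_x(y)=g(d(x,y))$, where $g(r)=\frac1{2\pi}Q_{s-1}(\cosh r)$ and $Q_{s-1}$ is the Legendre function; see \cite[Chapter 1]{Iw}. It has a logarithmic singularity at $r=0$. As $r\to\infty$,
\begin{equation}\label{eq:g}
g=c_\lambda e^{-sr}+O(e^{-5r/2}),\qquad g'=-sg+O(e^{-5r/2}),\qquad c_\lambda\neq0 .
\end{equation}
The function $\varphi=\Im g$ is the smooth radial solution with $\varphi(0)=\frac14\tanh\pi\lambda$. The free Green function at $E+i\eta$ with pole $o$ converges to $g_o$ in $\cH'$ as $\eta\downarrow0$, uniformly in $E\in I$. We also use the real fundamental solution
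\[
\tilde g=\frac{\Im(sg)}{\Im s}=g+\frac{\bar s}{\Im s}\,\varphi .
\]

\begin{lemma}\label{lem:Psi}
Let $\chi=\chi_{o,b}$ and $\Lambda=\Lambda(o,\cdot)$. There is a function $\Psi=\chi\tilde g+\Upsilon$ with $(-\Delta-E)\Psi=(1+|b|^2)\delta_o$ such that, uniformly in $b$, $|\Upsilon|\lesssim1+|\log r|$ for $r=d(o,\cdot)\leq1$, and
\[
|\Upsilon|\lesssim\Lambda^{-3/2}\chi^{1/2},\qquad |\Psi|+|\nabla\Psi|\lesssim\Lambda^{-1/2}\chi\qquad\text{for }r\geq1 .
\]
\end{lemma}

\begin{proof}
Write $\xi=w/|w|$. The function $\varphi'(r)\Re(\bar b\xi)$ is a derivative of $\varphi(d(x,w))$ in $x$ at $x=o$, so it is a smooth solution of the homogeneous equation. Put
\[
\Psi=(1+|b|^2)\tilde g+\frac2{\Im s}\varphi'(r)\Re(\bar b\xi).
\]
By \eqref{eq:g}, $\Psi=\chi(\xi)\tilde g+O(\Lambda^{-5/2})$ for $r\geq1/2$. Moreover $|\chi(\xi)-\chi(w)|\leq3(1-|w|)\chi(w)^{1/2}$. With \eqref{eq:chi}, this bounds $\Upsilon$ and $\Psi$. The gradient bound follows from interior elliptic estimates, since $\log\chi$ is uniformly Lipschitz.
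\end{proof}

\subsection{Outgoing Green operators and their flux}
Let $L=-\Delta-E+W$, with $E\in I$ and $W$ complex-valued, $\|W\|_\infty\leq1$. We call $\|W\|_\infty$ the \emph{size}. We shall often use Caccioppoli's inequality: if $Lu=f$ and $q>0$ satisfies $|\nabla q|\lesssim q$, then
\begin{equation}\label{eq:cacc}
\int q|\nabla u|^2\lesssim\int q\,(|u|^2+|f|^2).
\end{equation}
For $\zeta\in C^\infty(\oD)$, the coefficients of $[L,\zeta]=-2\nabla\zeta\cdot\nabla-\Delta\zeta$ are $O(\Lambda(o,\cdot)^{-1})$. Thus $u\in\cH'$ and $Lu\in\cH$ imply $L(\zeta u)\in\cH$.

\begin{definition}\label{def:out}
An \emph{outgoing operator} for $L$ is a bounded operator $G:\cH\to\cH'$ such that, for all $f,f'\in\cH$:
\begin{enumerate}
\item[(G1)] $LGf=f$ and $\int f'\,Gf=\int f\,Gf'$;
\item[(G2)] $G(\zeta\cdot f)=\zeta\,Gf$ for all $\zeta\in C^\infty(\oD)$, where $\zeta\cdot f:=L(\zeta\, Gf)$;
\item[(G3)] the Hermitian form $M(f,f')=\frac1{2i}\int\big(Gf\,\overline{f'}-f\,\overline{Gf'}\big)$ is non-negative.
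\end{enumerate}
We regard $E$ and $W$ as part of the data of $G$.
\end{definition}

The basic example is the resolvent $G=(-\Delta+V-zm)^{-1}$, with $z=E+i\eta$ and $\eta>0$. In this case
\begin{equation}\label{eq:res}
W=V-z(m-1)-i\eta,\qquad M(f,f')=\eta\int Gf\,\overline{Gf'}\,m\,dx .
\end{equation}
The definition is designed to survive the limit $\eta\to0$.

Let $g_x^0$ be $g_x$ multiplied by a fixed radial cut-off, equal to $1$ near $x$ and supported in $\BB(x,1)$. Then $f_x=\delta_x-Lg_x^0$ is supported in $\BB(x,1)$ and bounded in $L^2$. By (G1), the kernel of $G$ is symmetric and is given by
\begin{equation}\label{eq:kernel}
G(x,\cdot)=G_x=g_x^0+Gf_x .
\end{equation}
Hence $G(x,y)-g(d(x,y))$ is continuous, and $M$ has the continuous kernel $\Im G(x,y)$.

For real $\zeta$, $u=Gf$ and $u'=Gf'$, condition (G2) and an integration by parts give
\begin{equation}\label{eq:flux}
M(\zeta\cdot f,f')=\frac1{2i}\int\zeta\,(u\overline{f'}-f\overline{u'})+\frac1{2i}\int\nabla\zeta\cdot(\overline{u'}\nabla u-u\nabla\overline{u'})=M(f,\zeta\cdot f').
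\end{equation}
Also $\zeta\cdot(\zeta'\cdot f)=(\zeta\zeta')\cdot f$, so $M(\zeta^2\cdot f,f)=M(\zeta\cdot f,\zeta\cdot f)\geq0$. Consequently
\[
\mu_f(\zeta)=M(\zeta\cdot f,f)
\]
defines a positive measure on $\oD$ of mass $M(f,f)$, the \emph{flux} of $f$. Its restriction to $\DD$ is $-\Im W|u|^2dx$. If $W$ is real, $\mu_f$ is therefore carried by $\partial\DD$. If moreover $f$ has compact support, then \eqref{eq:flux} applied to $\zeta(1-\theta_r)$ yields
\begin{equation}\label{eq:fluxinf}
\mu_f(\zeta)=-\lim_{r\to\infty}\int\zeta\,\nabla\theta_r\cdot\Im(\bar u\nabla u).
\end{equation}

\subsection{Stationary fields}\label{ss:stat}
A random object on $\DD$ is \emph{stationary} if its law is invariant under $\mathrm{PSU}(1,1)$. A \emph{field} is a measurable scalar function $F(x)$ of the object and of $x\in\DD$, unchanged when both are moved by the same isometry. We write $\|F\|_2^2=\EE|F(o)|^2$. Any two points are exchanged by a rotation, so every such function of two points satisfies
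\begin{equation}\label{eq:mtp}
\EE F(x,y)=\EE F(y,x).
\end{equation}
This is the mass transport principle, as in \cite{BS}. Let $\Av_rF(x)$ be the mean of $F$ on $\BB(x,r)$. The object has \emph{gap} $\beta>0$ if every square-integrable field satisfies
\begin{equation}\label{eq:gap}
\|\Av_rF-\EE F(o)\|_2\leq\beta^{-1}e^{-\beta r}\|F\|_2\qquad(r\geq1).
\end{equation}

Pulling back $V_p,m_p,A_p$ by a uniformly distributed element of $\Gamma_p\backslash\mathrm{PSU}(1,1)$ produces a stationary object. Its fields are functions on $X_p$, and $\EE$ is the mean over $X_p$. The operator $\Av_r$ multiplies a Laplace eigenfunction by the mean over a ball of the corresponding spherical function. These spherical functions decay exponentially, uniformly for eigenvalues at least $\nu_*$. So \eqref{eq:gap} holds with some $\beta=\beta(\nu_*)$, which we fix.

\begin{lemma}\label{lem:liou}
If $\Re a>0$, the map $h\mapsto\int h(\xi)P(\cdot,\xi)^a\,d\xi$ is injective on $L^1(\partial\DD)$. Let $t\in\RR$, and let $h$ be a uniformly bounded random function such that $F(x)=\int h(\xi)P(x,\xi)^{1+it}d\xi$ is a field of a stationary object with gap $\beta$. If $t\neq0$, or if $\EE F(o)=0$, then $h=0$ almost surely.
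\end{lemma}

\begin{proof}
Expand $P(x,\xi)^a=(1-|x|^2)^a(1-x\bar\xi)^{-a}(1-\bar x\xi)^{-a}$ in powers of $x$ and $\bar x$. No binomial coefficient of the last two factors vanishes, so the transform determines all Fourier coefficients of $h$.

Next, $-\Delta F=(t^2-it)F$. By \eqref{eq:mtp}, $y\mapsto\EE[\overline{F(o)}F(y)]$ is real. Taking its Laplacian at $o$ gives $t\|F\|_2^2=0$. If $t=0$, then $\Av_rF=F$, and \eqref{eq:gap} gives $F=\EE F(o)$.
\end{proof}

\section{Estimate on the Green function of the universal cover}\label{sec:green}

The aim of this section is to bound the amplitude of a wave by its flux, uniformly in $\eta$. On trees, conservation of flux was used for this purpose in \cite{ASW}, and moment bounds were obtained in \cite{Kl,FHS}. Here there is no recursion and no independence. We proceed in four steps.
\begin{itemize}
\item[(i)] Where $G$ is close to $g$, the flux controls the amplitude. Elsewhere, the amplitude is controlled by its values on a large circle.
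\item[(ii)] If points of the second kind are rare, the spectral gap turns this into an $L^2$ bound for the ratio of squared amplitude to flux.
\item[(iii)] This bound gives compactness. When $W=0$, the only stationary outgoing operator which obeys it is $g$. So the bound forces $G$ to be very close to $g$ at most points.
\item[(iv)] Steps (ii) and (iii) close a continuity argument in $\eta$.
\end{itemize}

\subsection{Two pointwise inequalities}

\begin{note}
Given $b\in\DD$ and $f\in\cH$, let $\sigma=\Lambda(b,\cdot)|f|^2dx$. At a point $x$ we abbreviate $\chi=\chi_{x,b}$. For a function $U\geq0$, put
\[
\cN U(x)=\int\Lambda(x,\cdot)^{-3/4}\chi U,\qquad
\cS_rU(x)=e^{-r}\Big(\int_{\Omega_r(x)}(\chi U)^{1/2}\Big)^2 .
\]
The distance from $G$ to $g$ at $x$ is measured by $\err_G(x)=\|G_x-g_x\|_{x,-1}$.
\end{note}

For $u=Gf$ and $U=|u|^2$, \eqref{eq:chi} and \eqref{eq:cacc} give
\begin{equation}\label{eq:comm}
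\|\chi f\|_{x,1}^2\leq\sigma(\chi),\qquad \|[L,\chi]u\|_{x,5/4}^2\lesssim\cN U(x)+\sigma(\chi).
\end{equation}

\begin{lemma}\label{lem:point}
There is $C_1\geq1$ with the following property. Let $G$ be outgoing of size at most $\eps$, let $f\in\cH$, $U=|Gf|^2$ and $x,b\in\DD$. For all $r\geq1$,
\begin{equation}\label{eq:bad}
U(x)\leq C_1\big(\sigma(\chi)+\eps^2e^r\,\cN U(x)+\cS_rU(x)\big).
\end{equation}
If $\err_G(x)\leq1$, then also
\begin{equation}\label{eq:good}
U(x)\leq C_1\big(\sigma(\chi)+\mu_f(\chi^2)+(\err_G(x)^2+\eps^2)\,\cN U(x)\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $x=o$ and $u=Gf$. By Lemma~\ref{lem:Psi},
\[
(1+|b|^2)u(o)=\int\Psi\,(-\Delta-E)(\theta_ru)=\int\theta_r\Psi f-\int\theta_r\Psi Wu+\int u\,[\Delta,\theta_r]\Psi .
\]
By Cauchy--Schwarz, the first term is $O(\|\chi f\|_{o,1})$ and the second is $O(\eps e^{r/2}\cN U(o)^{1/2})$. The function $[\Delta,\theta_r]\Psi$ is supported in $\Omega_r(o)$, where it is $O(e^{-r/2}\chi^{1/2})$. This proves \eqref{eq:bad}.

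Now put $K=[L,\chi]u$. Substitute $\Psi=\chi\tilde g+\Upsilon$ in the first equality above, commute $\chi$ with $-\Delta-E$, and let $r\to\infty$. The limit is justified by $\tilde g,u,\nabla u\in\cH'$ and $\Upsilon\in\cH$. Since $\chi(o)=1$, we obtain
\[
|b|^2u(o)=-\int\tilde gK+\int\Upsilon(f-Wu).
\]
On the other hand, (G2) gives $u(o)=\int G_o(\chi f+K)$. Adding,
\[
(1+|b|^2)u(o)=\int G_o\chi f+\int(G_o-g_o)K+\int\Upsilon(f-Wu)-\frac{\bar s}{\Im s}\int\varphi K .
\]
The last integral can be written as
\[
\int\varphi K=\int(\Im G_o)(\chi\cdot f)-\int(\Im G_o)\chi f-\int\Im(G_o-g_o)K .
\]
The Cauchy--Schwarz inequality for $M$, with second argument tending to $\delta_o$, gives
\[
\Big|\int(\Im G_o)(\chi\cdot f)\Big|^2\leq\mu_f(\chi^2)\Im G(o,o).
\]
As $\err_G(o)\leq1$, we have $\|G_o\|_{o,-1}\lesssim1$. Elliptic regularity for $(-\Delta-E)(G_o-g_o)=-WG_o$ then gives $\Im G(o,o)\lesssim1$. All remaining terms are bounded by Cauchy--Schwarz, using \eqref{eq:comm} and $\|\chi^{-1/2}\Upsilon\|_{o,1}\lesssim1$.
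\end{proof}

\subsection{Use of the spectral gap}
For a function $\gamma\geq0$, set
\[
\hg(x)=1+\|\gamma\|_{x,-5/4}.
\]
If $\gamma$ is a field, then $\|\hg\|_2\lesssim1+\|\gamma\|_2$. Let $\Phi$ be as in Lemma~\ref{lem:Phi}, and suppose that $U\leq\gamma\Phi$. Cauchy--Schwarz and that lemma give
\begin{equation}\label{eq:NS}
\begin{aligned}
\cN U(x)&\leq\Big(\int\Lambda^{-5/4}\gamma^2\chi\Phi\Big)^{1/2}\Big(\int\Lambda^{-1/4}\chi\Phi\Big)^{1/2}\lesssim\hg(x)\Phi(x),\\
\cS_rU(x)&\leq e^{-r}\int_{\Omega_r(x)}\gamma\ \int_{\Omega_r(x)}\chi\Phi\lesssim\Av_{r+1}\gamma(x)\,\Phi(x).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:absorb}
There exist $r_0\geq1$ and $\delta_0\in(0,1)$ with the following property. Suppose that a stationary object with gap $\beta$ determines, covariantly, a set $\cG\subset\DD$ with $\PP(o\notin\cG)\leq\delta_0$ and a family of triples $(U,\varpi,b)$ with $\varpi\neq0$. Put $\Phi(x)=\varpi(\chi_{x,b})$. Assume that, for a constant $T\geq1$, all members of the family satisfy
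\begin{equation}\label{eq:hyp}
U\leq T\Phi+\delta_0\,\cN U+2C_1\one_{\DD\setminus\cG}\,\cS_{r_0}U .
\end{equation}
Let $\gamma(x)$ be the supremum of $U(x)/\Phi(x)$ over the family. If $\gamma$ is a square-integrable field, then $\|\gamma\|_2\leq4T$.
\end{lemma}

\begin{proof}
By \eqref{eq:NS}, with $C$ independent of $r_0$ and $\delta_0$,
\[
\gamma\leq T+C\delta_0\hg+C\one_{\DD\setminus\cG}\Av_{r_0+1}\gamma .
\]
Separating the mean of $\gamma$ and using \eqref{eq:gap}, we get
\[
\|\one_{\DD\setminus\cG}\Av_{r_0+1}\gamma\|_2\leq(\delta_0^{1/2}+\beta^{-1}e^{-\beta r_0})\|\gamma\|_2 .
\]
For $r_0$ large and $\delta_0$ small, this yields $\|\gamma\|_2\leq T+1+\frac12\|\gamma\|_2$.
\end{proof}

In our applications the supremum can be restricted to a countable dense family, so $\gamma$ is measurable.

\subsection{Admissible operators and compactness}
For an outgoing operator, define
\[
\gamma_G(x)=\sup_{f\in\cH\setminus\{0\},\ b\in\DD}\ \frac{|Gf(x)|^2}{(\mu_f+\sigma)(\chi_{x,b})}.
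\]
For later use we treat two operators at once. Primes refer to the second one.

\begin{definition}
A \emph{coupling} of outgoing operators $G,G'$ is a continuous kernel $B$ such that $B(f,f')=\iint f(w)B(w,x)\overline{f'(x)}\,dw\,dx$ satisfies
\[
|B(f,f')|\leq c\,M(f,f)^{1/2}M'(f',f')^{1/2}\qquad(f,f'\in C_c^\infty(\DD))
\]
with $c\leq1$. The best constant is denoted by $\|B\|$, and the form extends continuously to $\cH\times\cH$. The coupling is an \emph{intertwiner} if $B(\zeta\cdot f,f')=B(f,\zeta\cdot f')$ for all real $\zeta\in C^\infty(\oD)$, the two actions being those of $G$ and $G'$ respectively.

A random triple $(G,G',B)$, with $B$ a coupling, is \emph{admissible} if it is stationary with gap $\beta$, the energies $E,E'$ are not random, and $\|\gamma_G\|_2,\|\gamma_{G'}\|_2\leq16C_1$. We call $G$ admissible if $(G,G,0)$ is.
\end{definition}

\begin{lemma}\label{lem:cons}
\emph{(a)} Every outgoing operator satisfies
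\[
M(f,f)\lesssim\hg_G(x)\|f\|_{x,1}^2,\quad \|Gf\|_{x,-3/4}\lesssim\hg_G(x)\|f\|_{x,1},\quad \|G_x\|_{x,-3/4}\lesssim\hg_G(x).
\]
On each compact subset of $\DD\times\DD$, the $C^{1/2}$ norm of the kernel $G-g$ is $O(\hg_G(o))$.

\emph{(b)} Let $F\geq0$ be a square-integrable field of an admissible triple. Almost surely, for all $f,f'\in C_c^\infty(\DD)$,
\[
\liminf_{r\to\infty}\int_{r-1\leq d(o,\cdot)\leq r+2}F\,(|Gf|^2+|G'f'|^2)<\infty .
\]
\end{lemma}

\begin{proof}
(a) Take $b=x$ and $\varpi=\mu_f+\sigma$. Then $\chi_{x,x}=1$ and $\Phi(x)=M(f,f)+\|f\|_{x,1}^2$. By \eqref{eq:NS}, $\|Gf\|_{x,-3/4}^2\lesssim\hg_G(x)\Phi(x)$. Since $M(f,f)\leq\|f\|_{x,1}\|Gf\|_{x,-3/4}$, it follows that $\Phi(x)\lesssim\hg_G(x)\|f\|_{x,1}^2$. This proves the first two bounds. The others follow from \eqref{eq:kernel}, local $H^2$ estimates and symmetry, because $\hg_G(x)\lesssim\hg_G(o)$ on compact sets.

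(b) If $d(x,y)\geq1$, then $G(x,y)=Gf_x(y)$. Lemma~\ref{lem:Phi} with $b=x$ and the bound on $\Phi(x)$ give
\[
\int_{y\in\partial\BB(x,r)}\frac{|G(x,y)|^2}{1+\gamma_G(y)}\lesssim\hg_G(x)\qquad(r\geq1).
\]
Multiply by $F(x)$, take expectations, and exchange $x$ and $y$ using \eqref{eq:mtp}:
\begin{equation}\label{eq:mt}
\EE\int_{y\in\partial\BB(x,r)}\frac{F(y)|G(x,y)|^2}{1+\gamma_G(x)}\lesssim\|F\|_2 .
\end{equation}
For $f$ supported in a ball $Q$, we have
\[
|Gf(y)|^2\leq\|f\|_\infty^2\int_Q(1+\gamma_G)\ \int_Q\frac{|G(x,y)|^2}{1+\gamma_G(x)}\,dx .
\]
The first integral is almost surely finite. By \eqref{eq:mt}, the second, multiplied by $F(y)$ and integrated over the annulus, has bounded expectation as $r\to\infty$. Add the same quantity for $G'$, apply Fatou's lemma, and let $Q$ run through an exhausting sequence.
\end{proof}

We topologise triples by convergence of $E,E'$, weak-$*$ convergence of $W,W'$, and locally uniform convergence of the kernels $G-g$, $G'-g'$ and $B$. Here $g'$ denotes the free kernel at $E'$. These data lie in a Polish space on which $\mathrm{PSU}(1,1)$ acts continuously.

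\begin{lemma}\label{lem:compact}
Every sequence $(G_n,G_n',B_n)$ of admissible triples has a subsequence converging in law to an admissible triple $(G,G',B)$. The subsequence can be realised on one probability space so that, almost surely, the triples converge, $\hg_{G_n}(o)$ and $\hg_{G_n'}(o)$ stay bounded, and
\[
B_n(\zeta\cdot f,\zeta'\cdot f')\to B(\zeta\cdot f,\zeta'\cdot f')\qquad(f,f'\in\cH,\ \zeta,\zeta'\in C^\infty(\oD)),
\]
where the actions on the left are those of $G_n,G_n'$.
\end{lemma}

\begin{proof}
The variables $\hg_{G_n}(o)$ and $\hg_{G'_n}(o)$ are bounded in $L^2$. By Lemma~\ref{lem:cons}(a), the kernels $G_n-g$ and $G_n'-g'$ are tight. So are the $B_n$: apply the coupling inequality to Dirac masses and their differences. Apply the theorems of Prokhorov and Skorokhod, with the two variables $\hg(o)$ as extra coordinates.

Almost surely, the $G_n$ are then uniformly bounded from $\cH$ to the space with norm $\|\cdot\|_{o,-3/4}$. Hence the limit kernel defines a bounded operator $G$, and $G_nf\to Gf$ in $\cH'$. By local $H^2$ bounds and \eqref{eq:cacc}, the convergence also holds locally uniformly, and for the gradients in $\cH'$. Therefore $\zeta f+[L_n,\zeta]G_nf\to\zeta\cdot f$ in $\cH$. The forms $B_n$ are uniformly bounded on $\cH\times\cH$ and converge on a dense set. Thus (G1)--(G3) and the coupling inequality pass to the limit, and the displayed convergence holds.

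Each ratio in the definition of $\gamma_G$ converges, so $\gamma_G\leq\liminf\gamma_{G_n}$. Fatou's lemma gives $\|\gamma_G\|_2\leq16C_1$, and likewise for $G'$. Stationarity is clearly preserved. Finally, \eqref{eq:gap} passes to the limit when $F(o)$ is a bounded continuous rotation-invariant function of the data, and such fields are dense.
\end{proof}

\subsection{Rigidity of the free Green function}
For a coupling, let $\mathfrak b_B(x)$ be the supremum of $|B(f,f')|$ over $\|f\|_{x,5/4}\leq1$ and $\|f'\|_{x,5/4}\leq1$.

\begin{proposition}\label{prop:rigid}
Let $(G_n,G'_n,B_n)$ be admissible triples whose sizes tend to zero. Assume that the $B_n$ are intertwiners and that $\EE B_n(o,o)\to0$. Then, in probability,
\[
G_n-g\to0\ \text{ locally uniformly},\qquad \err_{G_n}(o)\to0,\qquad \mathfrak b_{B_n}(o)\to0,
\]
and likewise for $G_n'$.
\end{proposition}

\begin{proof}
Take any limit $(G,G',B)$ given by Lemma~\ref{lem:compact}. Then $W=W'=0$ and $B$ is an intertwiner. Also $\EE B(o,o)=0$, since $B_n(o,o)$ is bounded in $L^2$. It suffices to prove that $G=g$, $G'=g'$ and $B=0$. Indeed, by Lemma~\ref{lem:cons}(a), the contributions to $\err_{G_n}(o)$ and $\mathfrak b_{B_n}(o)$ from outside a large ball are uniformly small.

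For $f\in C_c^\infty(\DD)$, Lemma~\ref{lem:cons}(b) allows us to apply Lemma~\ref{lem:far} of the appendix to $u=Gf$. This gives amplitudes $\alpha_f^\pm\in L^2(\partial\DD)$ with
\[
(\sinh r)^{1/2}u\sim\alpha_f^+e^{i\lambda r}+\alpha_f^-e^{-i\lambda r}.
\]
By \eqref{eq:fluxinf},
\begin{equation}\label{eq:freeflux}
\mu_f=\lambda\,(|\alpha_f^+|^2-|\alpha_f^-|^2)\,d\xi,
\end{equation}
so $|\alpha_f^-|\leq|\alpha_f^+|$. Let $u_1=Gf_1$ be a second such wave. If $\zeta$ vanishes on the supports of $f$ and $f_1$, then (G1) and (G2) give
\[
0=\int u_1L(\zeta u)=\int\nabla\zeta\cdot(u\nabla u_1-u_1\nabla u).
\]
Apply this to $\zeta(1-\theta_r)$, with $\zeta$ arbitrary, and let $r\to\infty$. We find $\alpha_f^+\alpha_{f_1}^-=\alpha_f^-\alpha_{f_1}^+$ almost everywhere.

Hence there is a function $h$ with $|h|\leq1$ such that $\alpha_f^-=h\alpha_f^+$ for all $f$. It is unique if we require it to vanish outside the essential union of the sets $\{\alpha_f^+\neq0\}$. By Lemma~\ref{lem:far}, moving the origin to $x$ replaces $h$ by $hP(x,\cdot)^{-2i\lambda}$. It replaces $d\xi$ by $P(x,\xi)\,d\xi$. Thus $\int hP(x,\cdot)^{1-2i\lambda}d\xi$ is a field, and Lemma~\ref{lem:liou} gives $h=0$. All $\alpha_f^-$ vanish, so $G=g$. In the same way $G'=g'$.

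Now $\alpha_f^+$ is a non-zero constant times $\int f(x)P(x,\cdot)^sdx$. These functions are dense in $L^2(\partial\DD)$, by the injectivity in Lemma~\ref{lem:liou}. By \eqref{eq:freeflux} and polarisation, $f\mapsto\sqrt\lambda\,\alpha_f^+$ identifies the Hilbert completion of $(\cH,M)$ with $L^2(\partial\DD)$, and $\zeta$ acts by multiplication. So $B$ corresponds to a contraction of $L^2(\partial\DD)$ commuting with all multiplications, which is itself a multiplication. This means that
\[
B(w,x)=\int h_1(\xi)P(w,\xi)^{s}P(x,\xi)^{\overline{s'}}\,d\xi
\]
with $h_1$ uniformly bounded. The field $B(x,x)$ has mean zero, and $s+\overline{s'}=1+i(\lambda'-\lambda)$. Lemma~\ref{lem:liou} gives $h_1=0$.
\end{proof}

\subsection{Continuity in the spectral parameter}

\begin{proposition}\label{prop:adm}
There exist $\eps_0,\eta_0>0$ with the following property. Let $(V,m)$ be stationary with gap $\beta$, and $\|V\|_\infty+\|m-1\|_\infty\leq\eps_0$. Then $G=(-\Delta+V-zm)^{-1}$ is admissible for all $z=E+i\eta$ with $E\in I$ and $0<\eta\leq\eta_0$.
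\end{proposition}

\begin{proof}
Choose $\delta_1\in(0,\delta_0]$ and $\eps_1>0$ with $C_1(\delta_1^2+\eps_1^2e^{r_0})\leq\delta_0$. By Proposition~\ref{prop:rigid}, after decreasing $\eps_1$, every admissible operator of size at most $\eps_1$ satisfies
\begin{equation}\label{eq:improve}
\EE\min(1,\err_G(o))\leq\delta_1^2/2 .
\end{equation}
By \eqref{eq:res}, our resolvents have size at most $\eps_1$ if $\eps_0$ and $\eta_0$ are small. Fix $E$, and let $e(\eta)$ be the left side of \eqref{eq:improve}. By the resolvent identity, $e$ is continuous on $(0,\eta_0]$. The same identity shows that, at $\eta=\eta_0$, the function $G_o$ differs from the free Green function at $z$ by $O(\eps_0\eta_0^{-2})$ in $L^2(\DD)$. Choosing first $\eta_0$ and then $\eps_0$ small, we get $e(\eta_0)\leq\delta_1^2$.

Suppose that $e(\eta)\leq\delta_1^2$. Then $\cG=\{\err_G\leq\delta_1\}$ satisfies $\PP(o\notin\cG)\leq\delta_0$. By Lemma~\ref{lem:point}, the triples $(|Gf|^2,\mu_f+\sigma,b)$ satisfy \eqref{eq:hyp} with $T=4C_1$. Moreover $\gamma_G\lesssim1/\eta$, because
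\[
|Gf(x)|^2\lesssim\int_{\BB(x,1)}(|Gf|^2+|f|^2),\qquad \mu_f=\eta m|Gf|^2dx,
\]
and $\chi_{x,b}\gtrsim1$ on $\BB(x,1)$. Lemma~\ref{lem:absorb} shows that $G$ is admissible, and then $e(\eta)\leq\delta_1^2/2$ by \eqref{eq:improve}.

Thus $e$ takes no value in $(\delta_1^2/2,\delta_1^2]$. By continuity, $e\leq\delta_1^2/2$ on all of $(0,\eta_0]$, and $G$ is admissible there.
\end{proof}

\section{A Schur lemma for stationary intertwiners}\label{sec:schur}

An observable which violates quantum ergodicity or mixing will produce a non-zero intertwiner of nearly zero mean. Proposition~\ref{prop:rigid} says only that its kernel is small at most points, which would leave a variance that is small with $\eps_0$. The next result gives exact vanishing at fixed strength.

\begin{proposition}\label{prop:schur}
There exists $\eps_2>0$ with the following property. Let $(G,G',B)$ be an admissible triple with $W,W'$ real and of size at most $\eps_2$. If $B$ is an intertwiner and
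\begin{equation}\label{eq:mean}
|\EE B(o,o)|\leq\eps_2\,\EE|B(o,o)|,
\end{equation}
then $B=0$ almost surely.
\end{proposition}

\begin{proof}
Otherwise we may multiply $B$ by a constant so that the essential supremum of $\|B\|$ is $1$. We shall prove that $\|B\|\leq1/2$.

\smallskip\noindent\emph{Step 1: a part of the flux.}
For $f,f'\in\cH$, not both zero, and $b\in\DD$, put
\[
U=|Gf|^2+|G'f'|^2,\qquad \mu=\mu_f+\mu'_{f'},\qquad \sigma=\Lambda(b,\cdot)(|f|^2+|f'|^2)\,dx .
\]
For real $\zeta$, let $\mu^B(\zeta)=2\Re B(\zeta\cdot f,f')$. Since $B$ is an intertwiner,
\[
|\mu^B(\zeta^2)|=|2\Re B(\zeta\cdot f,\zeta\cdot f')|\leq\mu(\zeta^2).
\]
So $\mu^B$ is a signed measure with $|\mu^B|\leq\mu$. Define
\[
\tilde\mu=(\mu-2\mu^B)^+ .
\]
It is enough to show that, almost surely, $\mu\ll\tilde\mu$ for all $f,f'\in C_c^\infty(\DD)$. Indeed, this forces $2\mu^B\leq\mu$. Taking total masses gives $4\Re B(f,f')\leq M(f,f)+M'(f',f')$, which means $\|B\|\leq1/2$.

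\smallskip\noindent\emph{Step 2: $\tilde\mu$ controls the amplitude.}
Let $\delta>0$ be a small constant. Fix $T_0\geq1$, independent of the triple, with $\PP(\hg_G(o)+\hg_{G'}(o)>T_0)\leq\delta_0/2$. Put
\[
\cG=\{\err_G+\err_{G'}+\mathfrak b_B\leq\delta\}\cap\{\hg_G+\hg_{G'}\leq T_0\}.
\]
By \eqref{eq:mean}, $|\EE B(o,o)|\lesssim\eps_2$. Proposition~\ref{prop:rigid} therefore gives $\PP(o\notin\cG)\leq\delta_0$ when $\eps_2$ is small in terms of $\delta$.

Let $x\in\cG$. Decompose $\chi\cdot f=\chi f+[L,\chi]Gf$, and similarly for $f'$. In $B(\chi\cdot f,\chi\cdot f')$, bound the term containing both commutators using $\mathfrak b_B(x)\leq\delta$, and the other three using Lemma~\ref{lem:cons}(a). With \eqref{eq:comm}, we obtain
\begin{align*}
|\mu^B(\chi^2)|&\lesssim\delta\big(\cN U(x)+\sigma(\chi)\big)+T_0\,\sigma(\chi)^{1/2}\big(\cN U(x)+\sigma(\chi)\big)^{1/2}\\
&\lesssim\delta\,\cN U(x)+T_0^2\delta^{-1}\sigma(\chi).
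\end{align*}
Since $\mu\leq\tilde\mu+2\mu^B$, the sum of the inequalities \eqref{eq:good} for $G$ and $G'$ becomes
\[
U(x)\lesssim T_0^2\delta^{-1}(\tilde\mu+\sigma)(\chi)+(\delta+\eps_2^2)\,\cN U(x)\qquad(x\in\cG).
\]
Outside $\cG$ we use \eqref{eq:bad}. Choose $\delta$, and then $\eps_2$, small. For every $t\in(0,1]$, the triples $(U,\tilde\mu+\sigma+t\mu,b)$ then satisfy \eqref{eq:hyp}, with $T$ independent of $t$.

The corresponding supremum $\gamma_t$ is at most $(\gamma_G+\gamma_{G'})/t$, so it is square-integrable. Lemma~\ref{lem:absorb} gives $\|\gamma_t\|_2\leq4T$. As $t\downarrow0$, $\gamma_t$ increases to a square-integrable field $\gamma_0$. Taking $b=o$, we have, for all $f,f'$,
\begin{equation}\label{eq:partial}
U\leq\gamma_0\Phi,\qquad \Phi(y)=\int_{\oD}\frac{(1-|y|^2)^2}{|1-\bar yw|^2}\,d(\tilde\mu+\sigma)(w).
\end{equation}

\smallskip\noindent\emph{Step 3: the amplitude controls $\mu$.}
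Work on the event of probability one given by Lemma~\ref{lem:cons}(b) for $F=1+\gamma_0$, and let $f,f'\in C_c^\infty(\DD)$. By that lemma and interior estimates, there are $Z<\infty$ and $r_k\to\infty$ such that
\[
\int_{\Omega_{r_k}(o)}\big((1+\gamma_0)U+|\nabla Gf|^2+|\nabla G'f'|^2\big)\leq Z .
\]
Since $W,W'$ are real, $\mu$ and $\tilde\mu$ are carried by $\partial\DD$. Let $\zeta\in C^\infty(\oD)$ with $0\leq\zeta\leq1$. The Poisson kernel is an approximate identity and $\sigma$ has compact support in $\DD$, so
\[
\int_{\Omega_r(o)}\zeta^2\Phi\longrightarrow4\pi\tilde\mu(\zeta^2)\qquad(r\to\infty).
\]
Apply Cauchy--Schwarz in \eqref{eq:fluxinf}. For $n\geq1$, split the annulus according to whether $\gamma_0\leq n$, and use \eqref{eq:partial} on that part:
\[
\mu(\zeta)^2\lesssim Z\limsup_{k}\int_{\Omega_{r_k}(o)}\zeta^2U\leq Z\Big(4\pi n\,\tilde\mu(\zeta^2)+\frac Zn\Big).
\]
Let $Y$ be a Borel set with $\tilde\mu(Y)=0$, and let $\zeta\to\one_Y$ in $L^1(\mu)$. As $\tilde\mu\leq3\mu$, we get $\mu(Y)^2\lesssim Z^2/n$ for every $n$. Hence $\mu(Y)=0$, as required.
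\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We view $V_p,m_p,A_p$ as a stationary object, as in Subsection~\ref{ss:stat}. Constants may now depend on $S$ and $l_{\min}$, except in the choice of $\eps_0,\eta_0$ and in part (c). Decrease $\eps_0$ so that $(1+\max I)\eps_0\leq\eps_2$.

By Proposition~\ref{prop:adm} and Lemma~\ref{lem:cons}(a), $\Im G_p(o,o;z)$ is bounded in $L^2$, uniformly in $p$, $\Re z\in I$ and $0<\Im z\leq\eta_0$. By Proposition~\ref{prop:rigid}, its distance in $L^1$ to $\frac14\tanh\pi\lambda$ tends to zero with the size. Since $\tau_p(\Im R_z)=\EE[m_p(o)\Im G_p(o,o;z)]$, part (c) follows, after decreasing $\eps_0$ and $\eta_0$ once more.

For (a) and (b), we split $A=A_p$ into self-adjoint parts for the measure $m_p\,dx$ and rescale. We may thus assume that $A$ is self-adjoint and of norm at most one, both on $\DD$ and on $X_p$. We write $A_{jk}=\langle A\psi_{k,p},\psi_{j,p}\rangle$ and $\nu_j=\nu_{j,p}$. Recall that $\tau_p$ is a trace on $\Gamma_p$-invariant operators. By unfolding, for any ball $Q$ centred at $o$,
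\begin{equation}\label{eq:unfold}
\tau_p(T)=\frac{\EE\Tr(\one_QT\one_Q)}{\Vol(Q)} .
\end{equation}

\subsection{The limit $\eta\to0$ on the universal cover}

\begin{proposition}\label{prop:cover}
Fix $\omega\in\RR$. For $z=E+i\eta$, put $A^z=A-\langle A\rangle_z$ if $\omega=0$, and $A^z=A$ otherwise. Then
\[
\eta\,\tau_p(R_{z+\omega}^*A^zR_zA)\longrightarrow0\qquad(\eta\downarrow0),
\]
uniformly in $p$ and in $E\in I\cap(I-\omega)$.
\end{proposition}

\begin{proof}
Take arbitrary sequences $p_n$, $E_n$ and $\eta_n\to0$; we omit the index $n$. Let $G,G'$ be the outgoing operators at $z$ and $z+\omega$. By \eqref{eq:res},
\[
B(f,f')=\tfrac12\eta\,\langle A^zGf,G'f'\rangle_{L^2(m\,dx)}
\]
is a coupling, and $(G,G',B)$ is admissible by Proposition~\ref{prop:adm}. The kernel $B$ represents the operator $\mathsf B=\frac12\eta R_{z+\omega}^*A^zR_z$ with respect to $m\,dx$. We check that every limit provided by Lemma~\ref{lem:compact} satisfies the hypotheses of Proposition~\ref{prop:schur}. The limits of $W,W'$ are real and of size at most $\eps_2$.

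A function $\zeta\in C^\infty(\oD)$ oscillates by $O(\Lambda(o,x)^{-1})$ on $\BB(x,S+1)$. Since $A$ has range $S$, this gives $\|[A,\zeta]u\|_{L^2}\lesssim_\zeta\|u\|_{o,-1}$. Hence, for real $\zeta$,
\[
|B(\zeta\cdot f,f')-B(f,\zeta\cdot f')|=\tfrac12\eta\,|\langle[A,\zeta]Gf,G'f'\rangle|\lesssim_\zeta\eta^{1/2}\|Gf\|_{o,-1}M'(f',f')^{1/2}.
\]
By Lemmas~\ref{lem:cons}(a) and~\ref{lem:compact}, the limit is an intertwiner.

Next, $\EE[m(o)B(o,o)]=\tau_p(\mathsf B)$. This vanishes if $\omega=0$, by the definition of $\langle A\rangle_z$. If $\omega\neq0$, then for all real $\nu$,
\[
\frac{\eta}{|\nu-z||\nu-z-\omega|}\lesssim_\omega\eta^{1/2}\Big(\frac\eta{|\nu-z|^2}+\frac\eta{|\nu-z-\omega|^2}+\frac1{1+\nu^2}\Big).
\]
Thus $|\tau_p(\mathsf B)|\lesssim_\omega\eta^{1/2}\tau_p(\Im R_z+\Im R_{z+\omega}+\Im R_i)\to0$. In both cases $|\EE B(o,o)|\leq\eps_0\EE|B(o,o)|+o(1)$. Since $B(o,o)$ is bounded in $L^2$, the limit satisfies \eqref{eq:mean}.

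Proposition~\ref{prop:schur} now shows that $B\to0$ locally uniformly, in probability. It remains to pass to traces. Let $Q'=\BB(o,S+1)$. By \eqref{eq:unfold}, $|\tau_p(\mathsf BA)|\lesssim\EE\|\one_{Q'}\mathsf B\one_{Q'}\|_{\mathrm{tr}}$. Partition $Q'$ into finitely many cells of diameter at most $\delta$. Let $\Pi$ be the orthogonal projection onto the functions supported in $Q'$ and constant on each cell. By \eqref{eq:res} and the H\"older bound of Lemma~\ref{lem:cons}(a),
\[
\eta\|R_z\one_{Q'}\|_{\mathrm{HS}}^2\lesssim\hg_G(o),\qquad \eta\|R_z(\one_{Q'}-\Pi)\|_{\mathrm{HS}}^2\lesssim\delta^{1/2}\hg_G(o),
\]
and likewise at $z+\omega$. Therefore
\[
\EE\|\one_{Q'}\mathsf B\one_{Q'}\|_{\mathrm{tr}}\leq\EE\|\Pi\mathsf B\Pi\|_{\mathrm{tr}}+O(\delta^{1/4}).
\]
The first term is $O_\delta(\EE\sup_{Q'\times Q'}|B|)$, which tends to zero because the supremum is bounded in $L^2$. Let $\delta\to0$.
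\end{proof}

\subsection{The limit $p\to\infty$ and the quantum variance}
As in \cite{BLS}, we express the variance through traces of resolvents. Let $R^X_z$ be the resolvent of $H_p$ on $X_p$. Then
\begin{equation}\label{eq:trace}
\eta\Tr\big((R^X_{z+\omega})^*AR^X_zA\big)=\sum_{j,k}\frac{\eta\,|A_{jk}|^2}{(\nu_j-\omega-\bar z)(\nu_k-z)} .
\end{equation}
We may assume that $J\cap(J-\omega)\neq\emptyset$, since otherwise the sum in (b) is empty for small $\eta$. Choose a smooth $\Theta:\RR\to[0,1]$ supported in $I\cap(I-\omega)$ and equal to $1$ near $J\cap(J-\omega)$. For real $a,a'$ and $z=E+i\eta$, we claim that
\begin{equation}\label{eq:window}
\Re\int\frac{\eta\,\Theta(E)\,dE}{(a-\bar z)(a'-z)}=\frac{4\pi\eta^2\,\Theta(a')}{4\eta^2+(a-a')^2}+O\Big(\frac{\eta^{1/2}}{1+a^2}+\frac{\eta^{1/2}}{1+a'^2}\Big).
\end{equation}
Replacing $\Theta(E)$ by $\Theta(a')$ gives the main term, by residues. By Cauchy--Schwarz, the error is at most
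\[
\Big(\pi\int\frac{\eta\,|\Theta(E)-\Theta(a')|^2}{|a'-z|^2}\,dE\Big)^{1/2}=O(\eta^{1/2}).
\]
If $a$ and $a'$ are both at distance at least $1$ from $I$, the main term vanishes and the integral is $O(\eta(1+|a|)^{-1}(1+|a'|)^{-1})$. This proves \eqref{eq:window}.

By Lemma~\ref{lem:traces}, $\sum_j(1+\nu_j^2)^{-1}\lesssim\Vol(X_p)$, and we have $\sum_k|A_{jk}|^2\leq1$. So the errors in \eqref{eq:window} contribute $O(\eta^{1/2}\Vol(X_p))$ when \eqref{eq:trace} is integrated against $\Theta$. Put
\[
\mathcal O_p(\eta)=\frac1{\Vol(X_p)}\sum_{j\neq k}\frac{4\pi\eta^2\,\Theta(\nu_k)\,|A_{jk}|^2}{4\eta^2+(\nu_j-\nu_k-\omega)^2}.
\]
If $\omega\neq0$, we discard the non-negative diagonal terms. Lemma~\ref{lem:traces} and Proposition~\ref{prop:cover} then give $\lim_{\eta}\limsup_p\mathcal O_p(\eta)=0$.

If $\omega=0$, we also introduce
\[
\mathcal V_p(\eta)=\frac1{\Vol(X_p)}\sum_j\int\frac{\eta\,\Theta(E)}{|\nu_j-z|^2}\,\big(A_{jj}-\langle A\rangle_z\big)^2dE .
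\]
Expand the square. The terms $A_{jj}^2$ give the diagonal part of \eqref{eq:trace}. By Lemma~\ref{lem:traces}, the other terms add up to $-\int\Theta\,\langle A\rangle_z\,\tau_p(A\Im R_z)\,dE+o(1)$ as $p\to\infty$. Applying the same lemma to \eqref{eq:trace}, we arrive at
\[
\mathcal V_p(\eta)+\mathcal O_p(\eta)=\Re\int\Theta(E)\,\eta\,\tau_p(R_z^*A^zR_zA)\,dE+O(\eta^{1/2})+o_{p\to\infty}(1).
\]
Both terms on the left are non-negative. By Proposition~\ref{prop:cover}, both vanish as $p\to\infty$ and then $\eta\to0$.

We next compare $N(X_p,J)$ with the volume. By the min-max principle, the eigenvalues of $H_p$ near $J$ are within $O(\eps_0)$ of those of $-\Delta_{X_p}$ with the same index. By \cite[Lemma 9.1]{LMS}, the number of the latter in any compact subinterval of $(1/4,\infty)$ of positive length is asymptotic to a positive multiple of $\Vol(X_p)$. Hence $N(X_p,J)\asymp\Vol(X_p)$ for large $p$, if $\eps_0$ is small in terms of $J$.

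For small $\eta$, each pair in the sum of part (b) has weight at least $4\pi/5$ in the sum defining $\mathcal O_p(\eta)$. This proves (b).

Finally, let $d_j=|A_{jj}-\langle A\rangle_{\nu_j+i\eta}|\leq2$. From $|\partial_E|\nu-z|^{-2}|\leq\eta^{-1}|\nu-z|^{-2}$ we get $|\partial_E\langle A\rangle_z|\leq2/\eta$. Thus $|A_{jj}-\langle A\rangle_z|\geq d_j/2$ whenever $|E-\nu_j|\leq\eta d_j/4$. For small $\eta$ it follows that
\[
\frac1{\Vol(X_p)}\sum_{\nu_j\in J}d_j^3\leq16\,\mathcal V_p(\eta).
\]
H\"older's inequality gives (a), and the proof of Theorem~\ref{thm:main} is complete.\qed

\begin{remark}
Parts (a) and (b) persist, with the same $\langle A_p\rangle_z$, if we add to $V_p$ any uniformly bounded real potential $V_p'$ with $\|V_p'\|_{L^2}^2=o(\Vol(X_p))$. By the resolvent identity and the bound on Green functions in Appendix~\ref{app:traces}, this changes $R_z^X$ by $o(\Vol(X_p)^{1/2})$ in Hilbert--Schmidt norm. So Lemma~\ref{lem:traces} and the limiting densities of eigenvalues are unaffected. The potentials of \cite{HLMSU} are therefore included, on surfaces with a uniform spectral gap.
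\end{remark}

\appendix

\section{Free waves at infinity}

The following description is classical; compare \cite{St}. We give a short proof of the form used above.

\begin{lemma}\label{lem:far}
Let $u=\int f(x)g_x\,dx+v$, where $f\in C_c^\infty(\DD)$ and $(-\Delta-E)v=0$ on $\DD$. Assume that $\liminf_r\|u\|_{L^2(\Omega_r(o))}<\infty$. Then there are $\alpha^\pm\in L^2(\partial\DD)$ such that, in polar coordinates $(r,\xi)$, the function
\[
(\sinh r)^{1/2}u-\alpha^+(\xi)e^{i\lambda r}-\alpha^-(\xi)e^{-i\lambda r}
\]
and its derivative in $r$ tend to zero in $L^2([t,t+1]\times\partial\DD)$ as $t\to\infty$. If $\alpha^-=0$, then $v=0$ and $\alpha^+=2^{-1/2}c_\lambda\int f(x)P(x,\cdot)^sdx$. Moving the origin to $x$ multiplies $\alpha^\pm$ by $P(x,\cdot)^{-1/2\pm i\lambda}$.
\end{lemma}

\begin{proof}
The term containing $f$ is handled by \eqref{eq:g} and
\begin{equation}\label{eq:buse}
d(o,w)-d(x,w)\to\log P(x,\xi)\qquad(w\to\xi).
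\end{equation}
Expand $(\sinh r)^{1/2}v=\sum_{k\in\mathbb Z}a_kv_k(r)\xi^k$, where $v_k$ is the real solution, regular at zero, of
\[
-v_k''+q_kv_k=\lambda^2v_k,\qquad q_k=\frac{k^2-1/4}{\sinh^2r}.
\]
As $q_k$ is integrable at infinity, we may normalise $v_k=\cos(\lambda r+t_k)+o(1)$, with the corresponding asymptotics for $v_k'$. Fatou's lemma gives $\sum|a_k|^2<\infty$.

For $k\neq0$, the function $e_k=v_k'^2+(\lambda^2-q_k)v_k^2$ satisfies $e_k(0+)=0$, $e_k(\infty)=\lambda^2$ and $e_k'=-q_k'v_k^2\geq2q_kv_k^2$. Hence $e_k\leq\lambda^2$ and $\int_0^\infty q_kv_k^2\leq\lambda^2/2$. It follows that
\[
\int_t^{t+1}(v_k'^2+\lambda^2v_k^2)\leq\tfrac32\lambda^2
\]
for all $t$. Dominated convergence in $k$ now gives the expansion, and $v$ contributes $\frac12\sum a_ke^{\pm it_k}\xi^k$ to $\alpha^\pm$. In particular, $\alpha^-=0$ forces $v=0$.

Finally, $\|\alpha^+\|_{L^2}+\|\alpha^-\|_{L^2}\asymp\limsup_r\|u\|_{L^2(\Omega_r(o))}$, and moving the origin changes the right side by at most a bounded factor. So it suffices to prove the last assertion when finitely many $a_k$ are non-zero. In that case the expansion is uniform in $\xi$, with smooth amplitudes, and the assertion follows from \eqref{eq:buse}.
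\end{proof}

\section{Comparison of traces on the surface and on the disc}\label{app:traces}

\begin{lemma}\label{lem:traces}
Let $A_p,A_p'$ be observables of range $S$. Uniformly for $z,z'$ in compact subsets of the upper half-plane, $\|R_z^X\|_{\mathrm{HS}}^2\lesssim\Vol(X_p)$ and
\[
\frac{\Tr\big((R^X_{z'})^*A_pR^X_zA'_p\big)}{\Vol(X_p)}-\tau_p(R_{z'}^*A_pR_zA_p')\longrightarrow0\qquad(p\to\infty).
\]
\end{lemma}

\begin{proof}
Let $l=\min(1,l_{\min})$ and $L=-\Delta+V_p-zm_p$. On a ball of radius $l$ about $w$ we have $|u(w)|\lesssim\|u\|_{L^2}+\|Lu\|_{L^2}$. By duality, the Green functions $G_w^X$ on $X_p$ and $G_w$ on $\DD$ are bounded in $L^2$, uniformly in $w$ and $p$. This proves the first assertion.

Put $Q=\BB(x,l)$ and $Q'=\BB(x,l+S)$. Each of the two normalised traces is the mean over $x\in X_p$ of
\[
\Vol(Q)^{-1}\big\langle A_p(R_z\one_{Q'})A_p'\one_Q,\ R_{z'}\one_Q\big\rangle_{\mathrm{HS}},
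\]
computed on $X_p$ or on $\DD$ respectively. Both integrands are uniformly bounded.

Suppose that $\InjRad_{X_p}(x)>r+S$, with $r$ large. Take a radial cut-off $\vartheta$, equal to $1$ on $\BB(x,r/2)$ and supported in $\BB(x,r)$, with $|\nabla\vartheta|+|\Delta\vartheta|\lesssim1/r$. For $w\in Q'$ we have $L(\vartheta G_w)=\delta_w+O_{L^2}(1/r)$, on $\DD$ and also on $X_p$. Hence both $G_w$ and $G_w^X$ are within $O(1/r)$ of $\vartheta G_w$ in $L^2$, and the two integrands differ by $O(1/r)$. By assumption (1), the remaining points $x$ have vanishing relative volume. Let $p\to\infty$ and then $r\to\infty$.
\end{proof}

\begin{thebibliography}{HLMSU26}

\bibitem[ABLM18]{ABLM} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.

\bibitem[ASW06]{ASW} M. Aizenman, R. Sims and S. Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields \textbf{136} (2006).

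\bibitem[ALM15]{ALM} N. Anantharaman and E. Le Masson, \emph{Quantum ergodicity on large regular graphs}, Duke Math. J. \textbf{164} (2015).

\bibitem[AS19]{AnSabri} N. Anantharaman and M. Sabri, \emph{Quantum ergodicity on graphs: from spectral to spatial delocalization}, Ann. of Math. \textbf{189} (2019).

\bibitem[AS26]{AnSaha} N. Anantharaman and S. Saha, \emph{Quantum ergodicity on large hyperbolic surfaces for local and pseudolocal operators}, arXiv:2605.07696.

\bibitem[BO26]{BO} S. Becker and I. Oltman, \emph{Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, arXiv:2609.20798.

\bibitem[BS01]{BS} I. Benjamini and O. Schramm, \emph{Percolation in the hyperbolic plane}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[BLS26]{BLS} C. Bordenave, C. Letrouit and M. Sabri, \emph{Quantum mixing on large Schreier graphs}, arXiv:2601.14182.

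\bibitem[BMMP26]{BMMP} F. Brumley, S. Marshall, J. Matz and C. Peterson, \emph{Quantum ergodicity in the Benjamini--Schramm limit for locally symmetric spaces}, arXiv:2604.01075.

\bibitem[CdV85]{CdV} Y. Colin de Verdi\`ere, \emph{Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. \textbf{102} (1985).

\bibitem[FHS07]{FHS} R. Froese, D. Hasler and W. Spitzer, \emph{Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Comm. Math. Phys. \textbf{269} (2007).

\bibitem[GMP77]{GMP} I. Goldsheid, S. Molchanov and L. Pastur, \emph{A pure point spectrum of the stochastic one-dimensional Schr\"odinger operator}, Funct. Anal. Appl. \textbf{11} (1977).

\bibitem[Hip25]{Hi} K. Hippi, \emph{Quantum mixing and Benjamini--Schramm convergence of hyperbolic surfaces}, arXiv:2512.15504.

\bibitem[HLMSU26]{HLMSU} K. Hippi, F. Lequen, S. Mikkelsen, T. Sahlsten and H. Uebersch\"ar, \emph{Quantum mixing for Schr\"odinger eigenfunctions in Benjamini--Schramm limit}, arXiv:2604.21582.

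\bibitem[Iwa02]{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[Kle98]{Kl} A. Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. \textbf{133} (1998).

\bibitem[LMS17]{LMS} E. Le Masson and T. Sahlsten, \emph{Quantum ergodicity and Benjamini--Schramm convergence of hyperbolic surfaces}, Duke Math. J. \textbf{166} (2017).

\bibitem[OAI26]{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, github.com/openai/math.

\bibitem[\v{S}ni74]{Sn} A. \v{S}nirel'man, \emph{Ergodic properties of eigenfunctions}, Uspehi Mat. Nauk \textbf{29} (1974).

\bibitem[Str89]{St} R. Strichartz, \emph{Harmonic analysis as spectral theory of Laplacians}, J. Funct. Anal. \textbf{87} (1989).

\bibitem[Zel87]{Ze87} S. Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. \textbf{55} (1987).

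\bibitem[Zel96]{Ze96} S. Zelditch, \emph{Quantum mixing}, J. Funct. Anal. \textbf{140} (1996).

\end{thebibliography}
\end{document}
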